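\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{{\mathbb A}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\f}{{\mathbb F}}
\newcommand{\gal}{\operatorname{Gal}}

\begin{document}

\title[Weak approximation for conic bundles]
{Weak approximation for conic bundles\\ defined over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a conic bundle $X$ over a projective space, defined over any finite field $\f_q$, satisfies weak approximation at all finite places of $\f_q(u)$. Moreover, every morphism from a finite, reduced subscheme of $\p^1$ to $X$ extends to $\p^1$. There is no condition on $q$ or on the singular fibers.
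\end{abstract}

\maketitle

Let $X$ be a conic bundle over a projective space, defined over $k=\f_q$. We find morphisms $\p^1\to X$ with prescribed values at any finite set of closed points, and with prescribed jets at all of them except $\infty$; see Theorem~\ref{main.thm}. In arithmetic terms, $X$ satisfies weak approximation at the finite places of $K:=k(u)$.

By \cite{KS03}, values can be prescribed on any smooth, projective, separably rationally connected variety, provided that $q$ is large in terms of the variety and of the total degree of the points. Over a fixed field this controls only boundedly many points. It is an open problem whether the assumption on $q$ can be dropped. Theorem~\ref{main.thm} settles this for conic bundles, hence also for cubic hypersurfaces that contain a line; see Example~\ref{cubic.exmp}.

For conic bundle surfaces, \cite{Bou24} derives weak approximation outside a finite set of places from the function field form of a conjecture of Colliot-Th\'el\`ene and Sansuc. Our proof is unconditional. For odd $q$ the conjecture also predicts that the higher jets at $\infty$ can be prescribed, and this we do not prove; see Remarks~\ref{bou.rem} and~\ref{infty.rem}.

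The usual route to weak approximation on conic bundles goes through Schinzel's hypothesis \cite{CTS82, CTSD94}. For polynomials with constant coefficients, a form of it is known when $q$ is large \cite{Pol08}. As in \cite[Sec.9]{HW16}, prime values are more than one needs; it is enough that the prime factors split in a given extension. Theorem~\ref{poly.thm} achieves this for constant field extensions, for every $q$.

Its proof composes a Dickson polynomial, an Artin-Schreier polynomial, one of Cohen's sublinearized polynomials \cite{Coh90}, and a polynomial with a single critical value. The last one is obtained by Abhyankar's device of inserting a $p$th power that the derivative does not see \cite{Abh57}. The main point is that a sublinearized polynomial can rescale many points independently, while remaining injective on a given infinite field.

Throughout, $p$ is the characteristic of $k$, and $\deg x:=[k(x):k]$ for $x\in\bar k$. Morphisms are defined over $k$, and $K_v$ is the completion of $K$ at a closed point $v\in\p^1$.

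\begin{thm}\label{main.thm}
Let $X$ be a smooth, projective $k$-variety. Assume that $k(X)$ is the function field of a smooth conic, or of any Severi-Brauer variety, over $k(t_1,\dots,t_r)$. Then the following hold.
\begin{enumerate}
\item Let $Z\subset\p^1$ be a finite subscheme that is reduced or empty at $\infty$. Then every morphism $Z\to X$ extends to a morphism $\p^1\to X$.
\item $X(K)$ is dense in $\prod_{v\neq\infty}X(K_v)$.
\end{enumerate}
\end{thm}

Since $X$ is projective, its $K$-points are morphisms $\p^1\to X$, and its $K_v$-points are formal arcs at $v$. Thus (\ref{main.thm}.2) is the case $\infty\notin Z$ of (\ref{main.thm}.1). We use only two properties of conics, so we prove a general fibration theorem.

\begin{thm}\label{fib.thm}
Let $X$ be a smooth, projective, integral $k$-variety with a $k$-point. Let $U\subset X$ and $V\subset\A^r_k$ be dense, open subsets, and $\pi:U\to V$ a smooth morphism with geometrically integral fibers. Assume that, for every $b\in V(K)$, the $K$-variety $U_b:=\pi^{-1}(b)$
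\begin{enumerate}
\item has a point over $\bar k(u)$, and
\item satisfies the Hasse principle and weak approximation.
\end{enumerate}
Then the conclusions of Theorem~\ref{main.thm} hold for $X$.
\end{thm}

The substitute for Schinzel's hypothesis is the following.

\begin{thm}\label{poly.thm}
Let $S\subset\bar k$ be a finite set that does not contain all of $k$. Let $D\in k[u]$ be a nonzero polynomial with no root in $S$, and $n\geq 1$. Then there is a nonconstant $f\in k[u]$ such that
\begin{enumerate}
\item $f\equiv u \bmod D$, and
\item $n$ divides $\deg x$ for every $x\in f^{-1}(S)$.
\end{enumerate}
\end{thm}

We prove Theorem~\ref{poly.thm} first, and return to the other two in Paragraphs~\ref{fib.pf}--\ref{main.pf}.

\begin{say}[Neutral polynomials]\label{neutral.say}
Fix a finite field $E$ with $k\subset E\subset\bar k$. Call $g\in k[u]$ {\it neutral} if it permutes $E$, and its derivative $g'$ has no zero in $E$. A composite of neutral polynomials is neutral.

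Let $S\subset\bar k\setminus E$ be finite and $\gal(\bar k/k)$-stable. If $g$ is neutral, then $g^{-1}(S)$ has the same properties. Replacing $S$ by $g^{-1}(S)$ is called {\it pulling back.} Since $\deg g(x)$ divides $\deg x$, if all points of $S$ have degree divisible by $n$, then this stays true after pulling back.

We also need the following observation. If $F_1\subset F_2$ are finite fields, then $|F_2^*/F_1^*|\equiv [F_2:F_1]$ modulo $|F_1^*|$. Therefore
$$
\gcd\bigl(|F_2^*/F_1^*|,\ |F_1^*|\bigr)=1
\quad\mbox{if $[F_2:F_1]$ is a power of $p$.}
\eqno{(\ref{neutral.say}.1)}
$$
\end{say}

\begin{prop}\label{neutral.prop}
Let $S\subset\bar k\setminus E$ be finite and $\gal(\bar k/k)$-stable, and $n\geq 1$. Then there is a neutral $g$ such that every point of $g^{-1}(S)$ has degree divisible by $n$.
\end{prop}

The proof needs three lemmas. The first one turns the points of $S$ into roots of Artin-Schreier equations over a field that can be as large as we like.

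\begin{lem}\label{as.lem}
Let $S$ be as in Proposition~\ref{neutral.prop}. There is a finite field $k'\supset E$ with the following property. Let $k'\subset k_0\subset k_1$ be finite fields such that $[k_1:k_0]$ is a power of $p$, and set $Q:=|k_1|$. Then there is a neutral $g$ such that
$$
x^Q-x\in k_0^*\quad\mbox{for every } x\in g^{-1}(S).
\eqno{(\ref{as.lem}.1)}
$$
\end{lem}

Proof. Let $E'$ be the quadratic extension of $E$. Let $E_\infty$ (resp.\ $E'_\infty$) be the union of all extensions of $E$ (resp.\ $E'$) of $p$-power degree. We first arrange, by pulling back, that $S\cap E_\infty=\emptyset$.

Take a polynomial in $k[u]$ that is congruent to $u$ modulo $(u^{|E|}-u)^2$ and vanishes on $E'\setminus E$. It is neutral and maps $E'$ into $E$. After pulling back by it, $S\cap E'=\emptyset$.

Every element of $E$ (resp.\ $E_\infty$) can be written as $w+w^{-1}$ with $w$ in $E'$ (resp.\ $E'_\infty$). Write each $s\in S\cap E_\infty$ as $z_s+z_s^{-1}$, and choose a finite field $E'\subset E''\subset E'_\infty$ that contains all the $z_s$. Set $M:=|E''^*/E'^*|$. It is prime to $p$, and prime to $|E'^*|$ by (\ref{neutral.say}.1). The Dickson polynomial $T_M\in{\mathbb Z}[u]$ satisfies
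$$
T_M(w+w^{-1})=w^M+w^{-M},\qquad
T'_M(w+w^{-1})=Mw^{1-M}\sum_{i=0}^{M-1}w^{2i}.
$$
Since $w\mapsto w^M$ is injective on $E'^*$, the first formula shows that $T_M$ is injective on $E$. For $w\in E'^*$, the sum in the second formula is $M\neq 0$ if $w^2=1$, and $(w^{2M}-1)/(w^2-1)\neq 0$ otherwise. So $T_M$ is neutral.

Suppose that $x=w+w^{-1}\in E_\infty$ and $T_M(x)=s\in S$. Then $s\in E_\infty$ and $w^M=z_s^{\pm1}\in E''$. By (\ref{neutral.say}.1) the order of $E''(w)^*/E''^*$ is prime to $M$, hence $w\in E''$. Then $w^M\in E'$, so $s\in E'$, a contradiction. Thus, after pulling back by $T_M$, we have $S\cap E_\infty=\emptyset$.

Now let $k':=E(S)$. Given $k_0\subset k_1$, write $[k_1:E]=p^ie$ with $p\nmid e$, and set $R:=|E|^{p^i}$, so $Q=R^e$. The polynomial
$$
g(u):=u+u^R+u^{R^2}+\cdots+u^{R^{e-1}}
$$
has derivative $1$ and acts on $E$ as multiplication by $e$, hence it is neutral. If $g(x)=s\in S$, then $x^Q-x=s^R-s$. This lies in $k_0$, and it is nonzero since $s\notin E_\infty$. \qed
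\medskip

The second lemma rescales the $k_1$-lines in the degree $p$ extension of $k_1$, each by its own factor.

\begin{lem}\label{move.lem}
Let $k\subset k_1\subset k_2$ be finite fields with $[k_2:k_1]=p$. Set $Q:=|k_1|$ and $M:=(Q^p-1)/(Q-1)$, so $y\mapsto y^{Q-1}$ maps $k_2^*$ onto the group $\mu_M$ of $M$th roots of unity. Let $\ell$ be a prime divisor of $Q-1$, and $F$ the union of all finite extensions of $k_1$ of degree prime to $\ell$.

Let $a:\mu_M\to k_1^*$ be any $\gal(\bar k/k)$-equivariant map with $a(1)=1$. Then there is a $g\in k[u]$ such that
\begin{enumerate}
\item $g\bigl(a(y^{Q-1})\cdot y\bigr)=y$ for every $y\in k_2^*$,
\item $g$ is the identity on $k_1$, and $g'$ has no zero in $k_1$, and
\item $g$ is injective on $F$.
\end{enumerate}
\end{lem}

Proof. By (\ref{neutral.say}.1), $M$ is prime to $Q-1$, hence to $\ell$. So, for $\omega\in\mu_M$, there is a unique $b(\omega)\in k_1^*$ with $b(\omega)^M=a(\omega)^{-1}$. We claim that there is a $P\in k[z]$ such that $P(\omega)=b(\omega)$ for every $\omega\in\mu_M$, and
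$$
\mbox{every root of $P$ is nonzero, of multiplicative order divisible by $\ell$.}
\eqno{(\ref{move.lem}.4)}
$$
Since $b$ is equivariant and $p\nmid M$, it is given by a unit of $k[z]/(z^M-1)$. Set $\kappa:=k(\mu_\ell)$. Norms between finite fields are surjective, so this unit is the norm of a unit $R_0$ of $\kappa[z]/(z^M-1)$. By Dirichlet's theorem for $\kappa[z]$, every invertible residue class contains monic, irreducible polynomials of every large degree \cite[Thm.4.8]{Ros02}. So there is a monic, irreducible $R\in\kappa[z]$ of even degree, such that $R\equiv R_0 \bmod (z^M-1)$ and $R(0)$ generates $\kappa^*$. If $\rho$ is a root of $R$, then its norm $R(0)$ is a power of $\rho$, hence $\ell$ divides the order of $\rho$. We can take $P$ to be the product of the $\gal(\kappa/k)$-conjugates of $R$.

Let $\sigma(x):=x^{Q^p}$ be the Frobenius of $k_2$. Writing $P=\sum c_iz^i$, consider the additive polynomial
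$$
L(x):=P(\sigma)(x)=\textstyle{\sum_i} c_ix^{Q^{pi}}.
$$
All exponents are $\equiv 1 \bmod M$, so $L(x)=xH(x^M)$ for some $H\in k[u]$ with $H(0)=P(0)$. Set $g(u):=uH(u)^M$. Then
$$
g(x^M)=L(x)^M
\quad\mbox{and}\quad
g'(x^M)\,x^{M-1}=P(0)\,L(x)^{M-1}.
\eqno{(\ref{move.lem}.5)}
$$

Let $y\in k_2^*$, set $\omega:=y^{Q-1}$, and pick $x$ with $x^M=y$. Then $\sigma(x)=\omega x$ and $\sigma(\omega)=\omega$, hence $L(x)=P(\omega)x$. Therefore $g(y)=y/a(\omega)$. Multiplying $y$ by an element of $k_1^*$ does not change $\omega$, so this gives (\ref{move.lem}.1). It also shows that $g$ is the identity on $k_1$. By (\ref{move.lem}.5) we have $g'(y)\neq 0$, and $g'(0)=P(0)^M\neq 0$. This proves (\ref{move.lem}.2).

If $x\in F$, then $(\sigma^m-1)(x)=0$ for some $m$ prime to $\ell$. By (\ref{move.lem}.4), the polynomials $P$ and $z^m-1$ are relatively prime, so $L(x)=0$ implies that $x=0$. Thus $L$ is injective on $F$. Since $\mu_M\subset k_2\subset F$ and $\ell\nmid M$, Kummer theory shows that every element of $F$ is an $M$th power in $F$. Assume now that $g(x_1^M)=g(x_2^M)$ with $x_1,x_2\in F$. By (\ref{move.lem}.5), $L(x_1)=\zeta L(x_2)=L(\zeta x_2)$ for some $\zeta\in\mu_M$. Hence $x_1=\zeta x_2$ and $x_1^M=x_2^M$. \qed
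\medskip

The third lemma supplies the factors to rescale by.

\begin{lem}\label{omit.lem}
Let $\ell\neq p$ be a prime, $k_0$ a finite field containing $E$ and $\mu_\ell$, and $F$ the union of all finite extensions of $k_0$ of degree prime to $\ell$. Fix $m\geq 1$. Then there are a neutral $h$ and a constant $C$ with the following property.

Let $k\subset\kappa\subset F$ be a finite field with $|\kappa|>C$. Let $\Lambda\subset F^*$ be a $\gal(\bar k/\kappa)$-stable set of at most $m$ elements, such that $\mu_\ell\subset\kappa(\lambda)$ for every $\lambda\in\Lambda$. Then there is an $a\in\kappa^*$ such that $a\Lambda\cap h(F)=\emptyset$.
\end{lem}

Proof. Let $N>p|k_0|$ be a power of $\ell$ such that $N\equiv 1 \bmod p$. Since $\mu_\ell\subset k_0$, all roots of unity of $\ell$-power order in $F$ lie in $k_0$. Therefore
$$
\mbox{the order of $x^N$ is prime to $\ell$ for every $x\in F^*$.}
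\eqno{(\ref{omit.lem}.1)}
$$
Write $N=1+pe$, so $e\geq |E|$, and set
$$
r(u):=1+u^{e-|E|}\bigl(u^{|E|}-u\bigr),\qquad h(u):=1+(u-1)\,r(u)^p.
$$
Then $h$ is monic of degree $N$, and $h'=r^p$. Since $r=1$ on $E$, we see that $h$ is neutral. Its only finite critical value is $1$.

For $\lambda\in\bar k^*$ let $\Omega_\lambda$ be the splitting field of $h(u)-\lambda t$ over $\bar k(t)$, and $G_\lambda$ its Galois group. It is unramified outside $t=1/\lambda$ and $t=\infty$, and tamely ramified at $\infty$, since $p\nmid N$. For $\lambda\in\Lambda$, the intersection of $\Omega_\lambda$ with the composite of the $\Omega_{\lambda'}$, $\lambda'\in\Lambda\setminus\{\lambda\}$, is thus unramified over $\A^1$ and tame at $\infty$. By the Hurwitz formula it equals $\bar k(t)$. So the composite $\Omega$ of all the $\Omega_\lambda$, $\lambda\in\Lambda$, satisfies
$$
\gal\bigl(\Omega/\bar k(t)\bigr)=\textstyle{\prod_{\lambda\in\Lambda}}\,G_\lambda.
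\eqno{(\ref{omit.lem}.2)}
$$
The degree of $\Omega/\bar k(t)$ is at most $(N!)^m$, it is tame at $\infty$, and its local extensions over $t=1/\lambda$ are those of $\Omega_1$ over $t=1$. Hence the genus of $\Omega$ is bounded in terms of $h$ and $m$.

Pick one $\lambda$ in each $\gal(\bar k/\kappa)$-orbit of $\Lambda$. Set $d_\lambda:=[\kappa(\lambda):\kappa]$, and let $c_\lambda$ be a generator of $\kappa(\lambda)^*$. Substitute $\lambda t=c_\lambda\epsilon^{-N}$. By Hensel's lemma, the roots of $h(u)-\lambda t$ become Laurent series
$$
\epsilon^{-1}\bigl(\rho+O(\epsilon)\bigr)\in\bar k((\epsilon)),
\quad\mbox{one for each root $\rho$ of $u^N-c_\lambda$.}
$$
Raising the coefficients of Laurent series to the power $|\kappa(\lambda)|$ defines an automorphism $\psi_\lambda$ of $\Omega_\lambda$ over $\kappa(\lambda)(t)$. It permutes the roots of $h(u)-\lambda t$ in the same way as the Frobenius of $\kappa(\lambda)$ permutes the roots of $u^N-c_\lambda$.

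Since $\Lambda$ is Galois stable, $\Omega$ is Galois over $\kappa(t)$. Take $\phi\in\gal\bigl(\Omega/\kappa(t)\bigr)$ that acts on $\bar k$ as the Frobenius of $\kappa$. It permutes cyclically the $d_\lambda$ fields indexed by the orbit of $\lambda$. Replace $\phi$ by $\gamma\phi$, where $\gamma$ is in the factor $G_\lambda$ of (\ref{omit.lem}.2). This multiplies $\phi^{d_\lambda}|_{\Omega_\lambda}$ by $\gamma$, and has no effect on the other orbits. So we may assume that
$$
\phi^{d_\lambda}|_{\Omega_\lambda}=\psi_\lambda\quad\mbox{for each chosen $\lambda$.}
\eqno{(\ref{omit.lem}.3)}
$$

We finish as in the usual proof of Chebotarev's theorem. The fixed field of $\phi$ is the function field of a smooth, projective, geometrically integral curve $B$ over $\kappa$, and $\bar k(B)=\Omega$. At most $(m+2)(N!)^m$ points of $B$ lie over $0$, $\infty$ and the $1/\lambda$ for $\lambda\in\Lambda$. By the Weil bound, if $|\kappa|$ exceeds a constant $C$ depending only on $h$ and $m$, then $B$ has a $\kappa$-point other than these. Let $a\in\kappa^*$ be the value of $t$ there.

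Evaluation at this point maps the roots of $h(u)-\lambda t$ bijectively to the roots of $h(u)-a\lambda$, and turns $\phi$ into the Frobenius of $\kappa$. By (\ref{omit.lem}.3), the irreducible factors of $h(u)-a\lambda$ and of $u^N-c_\lambda$ over $\kappa(\lambda)$ have the same degrees. The order of $c_\lambda$ is divisible by $\ell$, so $u^N-c_\lambda$ has no root in $F$ by (\ref{omit.lem}.1). Since $\kappa(\lambda)\subset F$, neither has $h(u)-a\lambda$. The same then holds for the conjugates of $\lambda$ over $\kappa$. \qed

\begin{say}[Proof of Proposition~\ref{neutral.prop}]\label{prop.pf}
We use induction on $n$, the case $n=1$ being clear. By pulling back repeatedly, we may assume that $n$ is a power of a prime $\ell$.

Let $k_0\subset k_1$ be as in Lemma~\ref{as.lem}, with $[k_1:k_0]=p^j$, and let $k_2$ be the degree $p$ extension of $k_1$. Every $x$ that satisfies (\ref{as.lem}.1) lies in $k_2\setminus k_1$, and
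$$
p^{j+1}\mid \deg y\quad\mbox{for every } y\in k_2\setminus k_1.
\eqno{(\ref{prop.pf}.1)}
$$
Taking $j$ large settles the case $\ell=p$.

Assume next that $\ell\neq p$. By induction, after pulling back, $\ell-1$ divides the degree of every point of $S$. So $\mu_\ell\subset k(s)$ for every $s\in S$. Now we make our choices in the following order.

First take $k'$ from Lemma~\ref{as.lem}, and a finite field $k_0\supset k'$ whose degree over $k$ is divisible by $(\ell-1)n$. Let $F$ be the union of all finite extensions of $k_0$ of degree prime to $\ell$. Every element of $\bar k\setminus F$ has degree divisible by $n$. It is thus enough to find a neutral $g$ such that $g(F)\cap S=\emptyset$.

Then take $h$ and $C$ from Lemma~\ref{omit.lem}, with $m:=p|k_0|$. Finally choose $j$ such that $q^{p^j}>C$. This fixes $k_1\subset k_2\subset F$ and $Q=|k_1|$. Let $g_1$ be the polynomial given by Lemma~\ref{as.lem}, and set $S_1:=g_1^{-1}(S)\subset k_2\setminus k_1$.

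Let $x\in S_1$ and $\omega:=x^{Q-1}$. By (\ref{as.lem}.1),
$$
\omega=1+b/x\quad\mbox{for some } b\in k_0^*.
$$
Hence $\omega\in k_2\setminus k_1$, and fewer than $|k_0|$ points of $S_1$ give the same $\omega$. Set $\kappa:=k_1\cap k(\omega)$. Then $[k(\omega):\kappa]=p$, so $|\kappa|\geq q^{p^j}>C$ by (\ref{prop.pf}.1). Let $\Lambda$ be the set of those $y\in S_1$ for which $y^{Q-1}$ is conjugate to $\omega$ over $\kappa$. It is $\gal(\bar k/\kappa)$-stable and has at most $m$ elements, and $\mu_\ell\subset k\bigl(g_1(y)\bigr)\subset\kappa(y)$ for $y\in\Lambda$. So Lemma~\ref{omit.lem} gives an $a(\omega)\in\kappa^*$ such that $a(\omega)\Lambda\cap h(F)=\emptyset$.

Do this for one $\omega$ in each $\gal(\bar k/k)$-orbit of $\{x^{Q-1}:x\in S_1\}$. Since $a(\omega)\in k_1\cap k(\omega)$, these values extend to an equivariant map $a:\mu_M\to k_1^*$ as in Lemma~\ref{move.lem}, which we take to be $1$ on all other orbits. In particular $a(1)=1$. Both $S_1$ and $h(F)$ are Galois stable, hence
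$$
a(x^{Q-1})\cdot x\notin h(F)\quad\mbox{for every } x\in S_1.
\eqno{(\ref{prop.pf}.2)}
$$

Note that $F$ is also the union of the prime-to-$\ell$ extensions of $k_1$. Let $g_2$ be the polynomial given by Lemma~\ref{move.lem}; it is neutral by (\ref{move.lem}.2). Set
$$
g:=g_1\circ g_2\circ h.
$$
Suppose that $y\in F$ and $g(y)\in S$. Then $x:=g_2\bigl(h(y)\bigr)\in S_1$. By (\ref{move.lem}.1) and (\ref{move.lem}.3) we get that $h(y)=a(x^{Q-1})\cdot x$, contradicting (\ref{prop.pf}.2). \qed
\end{say}

\begin{say}[Proof of Theorem~\ref{poly.thm}]\label{poly.pf}
We may replace $S$ by the union of its Galois conjugates. Choose $E$ and $m\geq 1$ such that $D$ divides $D_1:=(u^{|E|}-u)^m$, and pick $c\in k\setminus S$. By the Chinese remainder theorem, there is a nonconstant $f_0\in k[u]$ such that $f_0\equiv u \bmod D$, and $f_0(x)=c$ for every $x\in E$ that is not a root of $D$. Then $S_0:=f_0^{-1}(S)$ is disjoint from $E$. Let $g$ be given by Proposition~\ref{neutral.prop} for $S_0$.

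Since $g(E)\subset E$, it maps the finite scheme $Z_1:=(D_1=0)$ to itself. This map is unramified and injective on geometric points. It is thus a closed embedding, hence an automorphism. The automorphism group of $Z_1$ is finite, so an iterate $g^{\circ i}$, with $i\geq 1$, is the identity on $Z_1$.

Set $f:=f_0\circ g^{\circ i}$. Then $f\equiv u \bmod D$. If $f(x)\in S$, then $g^{\circ(i-1)}(x)\in g^{-1}(S_0)$, hence $n$ divides $\deg x$. \qed
\end{say}

\begin{say}[Proof of Theorem~\ref{fib.thm}]\label{fib.pf}
Let $\varphi:Z\to X$ be as in (\ref{main.thm}.1). Since $X(k)\neq\emptyset$, we may enlarge $Z$ so that it contains $0$ and $\infty$, and is reduced at $\infty$.

For $v\in Z$ let $W_v\subset U(K_v)$ be the open set of those points whose arc in $X$ agrees with $\varphi$ on the part of $Z$ supported at $v$. Since $X$ is smooth, every jet lifts to an arc, and $U(K_v)$ is dense in $X(K_v)$. So $W_v\neq\emptyset$. Since $\pi$ is smooth, $\pi(W_v)$ is open in $V(K_v)$. By weak approximation for $\A^r$, there is a $b\in V(K)$ such that $U_b$ has a point $y_v\in W_v$ for every $v\in Z$.

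The fiber $U_b$ is smooth and geometrically integral. By the Lang-Weil estimates and Hensel's lemma, it has $K_v$-points for all but finitely many $v$. The remaining places are not in $Z$. Let $S\subset\bar k\setminus\{0\}$ be the set of geometric points lying over them. By (\ref{fib.thm}.1), $U_b$ has a point over $\f_{q^n}(u)$ for some $n$.

Apply Theorem~\ref{poly.thm} to $S$, $n$ and the equation $D$ of $Z\cap\A^1$. We get a finite morphism $f:\p^1\to\p^1$ that fixes $\infty$. Since $Z$ is reduced at $\infty$, it is the identity on $Z$. As $\pi$ is defined over $k$, composition with $f$ takes points of $U_b$ to points of
$$
Y:=U_{b\circ f}.
$$

We claim that $Y(K_w)\neq\emptyset$ for every place $w$. If $U_b$ has a point over $K_{f(w)}$, compose it with $f$. Otherwise $w$ lies over $S$, so its degree is divisible by $n$, and $K_w$ contains $\f_{q^n}(u)$. Both $U_b$ and $Y$ have points over the latter field. This proves the claim.

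For $v\in Z$, the point $y_v\circ f\in Y(K_v)$ is again in $W_v$, since $f$ is the identity on $Z$. By (\ref{fib.thm}.2), there is a $y\in Y(K)$ that lies in $W_v$ for every $v\in Z$. The corresponding morphism $\p^1\to X$ extends $\varphi$. \qed
\end{say}

\begin{say}[Proof of Theorem~\ref{main.thm}]\label{main.pf}
Spread out the Severi-Brauer variety to a Severi-Brauer scheme $\bar U\to V$ over a dense, open $V\subset\A^r$. After shrinking $V$, there is a common open subset $U$ of $X$ and $\bar U$ that meets every fiber.

A Severi-Brauer variety over $K$ becomes a projective space over $\bar k(u)$ by Tsen's theorem. If it has points over every $K_v$, then it is a projective space over $K$, by the Albert-Brauer-Hasse-Noether theorem. So (\ref{fib.thm}.1--2) hold.

It remains to find a $k$-point. Take $b\in V\bigl(k((w))\bigr)$, and let $n$ be the order of the Brauer class of $\bar U_b$. By local class field theory, $\bar U_b$ becomes a projective space over $k((w^{1/n}))$. So $X$ has a point over this field, and it specializes to a $k$-point. \qed
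\end{say}

\begin{rem}[Connection with \cite{Bou24}]\label{bou.rem}
Let $X\to\p^1$ be a conic bundle surface. The idea of splitting the generic conic by a base change $\p^1\to\p^1$ is classical; see the introduction of \cite{Bou24} for the work of Enriques, Iskovskikh, Yanchevski\u{\i} and Mestre. For odd $q$, Mestre uses one double cover, assuming that $q\geq\delta^22^{\delta-3}$, where $\delta$ is the degree of the locus of non-split fibers. In \cite{Bou24} towers of double covers are used, when this locus consists of rational points and at most two other points of restricted degrees.

Such base changes cannot give Theorem~\ref{main.thm}. A map that factors through a separable double cover of $\p^1$ by $\p^1$ is never bijective on $\p^1(k)$. By contrast, (\ref{main.thm}.1) includes curves $\p^1\to X$ whose projection to the base is the identity on $\p^1(k)$. This is why Lemma~\ref{omit.lem} uses the polynomial $h$ instead of $u^N$.

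Note also that (\ref{main.thm}.1) gives a single rational curve through any finite set of closed points of $X$. If two of them are in different fibers, then the curve is a multisection. So the unirationality of $X$ and the triviality of $R$-equivalence, the questions studied in \cite{Bou24}, are the case where $Z$ consists of two reduced points.
\end{rem}

\begin{rem}[The place at infinity]\label{infty.rem}
The base change $f$ in Paragraph~\ref{fib.pf} is a polynomial, so it is totally ramified at $\infty$. It preserves the value of an arc at $\infty$, but not its higher jets. Any rational place can play the role of $\infty$, but we do not obtain approximation to high order at all $q+1$ rational places at once. For this one would need a version of Theorem~\ref{poly.thm} for rational functions that are close to the identity at $\infty$ as well.
\end{rem}

\begin{exmp}[Cubic hypersurfaces]\label{cubic.exmp}
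Let $X\subset\p^{n+1}$ be a smooth cubic hypersurface over $k$, with $n\geq 2$. For $q\geq 8$, every map of sets $\p^1(k)\to X(k)$ extends to a morphism by \cite{Kol08}. Weak approximation at places whose residue field has at least $11$ elements is proved in \cite{TZ18}.

Assume that $X$ contains a line over $k$; this is always the case for $n\geq 5$ \cite{DLR17}. Then its equation is
$$
l_0x^2+l_1xy+l_2y^2+q_0x+q_1y+c=0,
$$
where the $l_i$, $q_i$ and $c$ are forms of degrees $1$, $2$ and $3$ in the other $n$ coordinates. The generic fiber of the projection from the line is a regular conic, so it is smooth at its rational points. Its non-smooth locus, if nonempty, has a rational point, unless $p=2$ and $l_1=q_0=q_1=0$. In the latter case the partial derivatives in $x$ and $y$ vanish identically. The other $n$ have a common zero, which is a singular point of $X$ by Euler's formula; this is impossible.

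Thus the generic conic is smooth, and Theorem~\ref{main.thm} applies to $X$ for every $q$, including $q\leq 7$.
\end{exmp}

\end{document}
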